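# The Exact Space–Time Trade-off for Simplex Range Reporting

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $d\ge2$ and every $\log n\le Q\le n$, we show that simplex range reporting in $\mathbb R^d$ with query time $O(Q+k)$, where $k$ is the output size, has space complexity $\Theta(n+(n/Q)^d)$ on a pointer machine. For $d\ge3$, a tight bound was previously known only for linear space. The method also gives improved lower bounds for stabbing and multilevel problems. In the semigroup model, we prove that linear space forces query time $\Omega(n^{1-1/d})$, which is optimal.

## 1. Introduction

Simplex range reporting asks us to store $n$ points of $\mathbb R^d$ so that the $k$ points in a query simplex can be listed quickly. Throughout, $d\ge2$ is fixed and $\log$ is the binary logarithm. A *slab* is the closed region between two parallel hyperplanes.

We use the standard pointer machine model [1, 2, 9]. A structure of size $S$ is a rooted directed graph with $S$ nodes. Each node has at most two pointers and stores at most one input element. A query explores a tree of pointers from the root and must visit a copy of every element it reports.

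*Query time $O(Q+k)$* means that at most $\lambda(Q+k)$ nodes are visited, for a constant $\lambda$. We assume $\log n\le Q\le n$. Nothing is lost by assuming $Q\ge\log n$, because queries with a single answer already force $Q=\Omega(\log n)$.

### Previous results

The conjectured trade-off is $S=\Omega((n/Q)^d)$. It holds in the plane by work of Chazelle and Liu [8], as observed in [1]. For $d\ge3$ the known bounds are as follows.

| Source | Space lower bound |
|---|---|
| Chazelle and Rosenberg [9] | $\Omega(n^{d-\varepsilon}/Q^d)$ |
| Afshani [1] | $\Omega\big((n/Q)^d/2^{O(\sqrt{\log Q})}\big)$ |
| Afshani and Cheng [2] | $\Omega(n^2/Q^{d/(d-1)})$ |
| **This paper** | $\Omega((n/Q)^d)$ |

The bound of [2] is tight for linear space, but it is polynomially weaker than that of [1] once $S=n^{1+\Omega(1)}$. Known upper bounds match the conjecture exactly at linear space and within polylogarithmic factors elsewhere [4, 5, 13].

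For stabbing products of $\ell$ planar slabs, with $\ell$ fixed, Afshani and Driemel [3] proved
$$S=\Omega\Big((n/Q)^2\big(\log(n/Q)/\log\log n\big)^{\ell-1}\Big).$$
In the semigroup model, Chazelle [6] proved $Q=\Omega(n/(S^{1/d}\log n))$, and he removed the logarithm for $d=2$.

### New results

**Theorem 1.** *For $\log n\le Q\le n$, the worst-case space needed for simplex range reporting with query time $O(Q+k)$ on a pointer machine is*
$$\Theta\big(n+(n/Q)^d\big).$$

Thus space $S$ forces $Q=\Omega(n/S^{1/d})$. This improves the query bound of [2] by the factor $(S/n)^{1-2/d}$ and removes the entire loss in [1]. The lower bound follows from the trivial bound $S\ge n$ and the case $\ell=1$ of the next theorem.

**Theorem 2.** *Fix $\ell\ge1$. Call a product of $\ell$ slabs of $\mathbb R^d$ an $\ell$-slab. In each setting below, query time $O(Q+k)$ requires*
$$S=\Omega\big((n/Q)^d\log^{\ell-1}(2n/Q)\big).$$

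*(a) Reporting. The input is $n$ independent uniform points of $([0,1]^d)^\ell$, and queries are $\ell$-slabs. With probability at least $1-5/n$, the bound holds simultaneously for all $Q$ and all structures.*

*(b) Stabbing. The input is a suitable set of $n$ $\ell$-slabs, and a query asks for those containing a given point.*

*Both statements also hold with simplices in place of slabs. The constants depend only on $d,\ell,\lambda$.*

Part (b) extends the bound of [3] to all dimensions and removes its $\log\log n$ factors, so it is new even in the plane.

**Theorem 3.** *In the semigroup arithmetic model over a faithful semigroup, simplex range searching with storage $n\le S\le n^d$ has worst-case query time*
$$\Omega\!\left(\frac{n/S^{1/d}}{\log\big(2\min\{S/n,\ n/S^{1/d}\}\big)}\right).$$
*In particular, linear storage requires time $\Omega(n^{1-1/d})$, matching the upper bound of [13].*

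Theorems 1 and 3 settle the first open problem of [2] and the semigroup question posed in its second. Theorem 2 addresses the third. We do not claim that Theorem 2 is tight for $\ell\ge2$, or that Theorem 3 is tight for superlinear storage.

### The idea

The proofs in [1, 6, 9] use the fact that few thin slabs contain a group of points whose convex hull is large. On a pointer machine, using groups of size $s$ costs a factor $2^{O(s)}$. A tight bound by this route would need constant-size groups that *all* span volume $\Omega(1/n)$. Whether such point sets exist is an open Heilbronn-type problem, even in the plane [10].

We show that a weaker property is enough. In a random point set, along every sequence of at least $C\log n$ distinct points, overlapping windows of constant size span volumes with *geometric mean* $\Omega(1/n)$. A traversal of a query tree supplies such a sequence, and a weighted count of subtrees turns the geometric mean into a space bound.

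## 2. A Heilbronn inequality along sequences

Fix $r,\ell\ge1$ and put $b=2r$. View a finite list $A$ of vectors in $\mathbb R^r$ as the columns of a matrix, and define
$$D(A)=\sqrt{\det(AA^{\mathsf T})}.$$
By the Cauchy–Binet formula, $D(A)^2$ is the sum of the squares of the $r\times r$ minors of $A$.

A *label* is a tuple $v=(v^1,\dots,v^\ell)\in(\mathbb R^r)^\ell$. For a list $A$ of labels, put $D(A)=\prod_iD(A^i)$, where $A^i$ is the list of $i$-th components. A *block* is a list of $b$ labels. We write $D(A,B)$ for $D$ of the concatenation of $A$ and $B$.

**Lemma 4.** *There is a finite constant $J=J(r,\ell)$ such that, whenever $D(A)>0$,*
$$\int D(A,B)^{-2r}D(B)^{-r}\,dB=J\,D(A)^{-r}.$$
*The integral is over all blocks $B$, with Lebesgue measure.*

*Proof.* The integral factors over the $\ell$ components, so assume $\ell=1$. Substitute $B=(AA^{\mathsf T})^{1/2}Y$. Then
$$dB=D(A)^{2r}dY,\qquad D(B)=D(A)D(Y),\qquad D(A,B)=D(A)\det(I+YY^{\mathsf T})^{1/2}.$$
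This gives the identity with
$$J=\int_{\mathbb R^{r\times2r}}\det(I+YY^{\mathsf T})^{-r}\det(YY^{\mathsf T})^{-r/2}\,dY.$$
This is a classical matrix beta integral. We check directly that it converges.

Let $y_1,\dots,y_r\in\mathbb R^{2r}$ be the rows of $Y$. Put
$$G_i=I_{2r}+\sum_{j\le i}y_jy_j^{\mathsf T},\qquad E_i=\operatorname{span}(y_1,\dots,y_i),\qquad z_i=G_{i-1}^{-1/2}y_i.$$
Then $\det G_i=(1+|z_i|^2)\det G_{i-1}$. Hence
$$\det(I+YY^{\mathsf T})=\det G_r=\prod_i(1+|z_i|^2),\qquad dy_i=\prod_{j<i}(1+|z_j|^2)^{1/2}\,dz_i.$$
The map $G_{i-1}^{1/2}$ preserves $E_{i-1}$ and is the identity on its orthogonal complement. Therefore
$$\det(YY^{\mathsf T})=\prod_i\operatorname{dist}(y_i,E_{i-1})^2=\prod_i\operatorname{dist}(z_i,E_{i-1})^2.$$
Integrating $z_r,\dots,z_1$ in turn and using rotation invariance, we get
$$J=\prod_{i=1}^r\int_{\mathbb R^{2r}}(1+|z|^2)^{-(r+i)/2}\operatorname{dist}(z,\mathbb R^{i-1})^{-r}\,dz.$$
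In polar coordinates, the angular integral is finite because $\mathbb R^{i-1}$ has codimension $2r-i+1>r$. The radial integral is $\int_0^\infty x^{r-1}(1+x^2)^{-(r+i)/2}dx$, which is finite because $i\ge1$. ∎

**Lemma 5.** *Let $n\ge2$, and let $R\subseteq[-n,n]^{r\ell}$ have volume $V\ge1$. Draw $N\le n$ independent uniform labels from $R$. With probability at least $1-1/n$, the following holds. For every integer $m\ge\log n$ and all pairwise disjoint blocks $B_0,\dots,B_m$ of distinct sample labels,*
$$\Big(\prod_{j=1}^mD(B_{j-1},B_j)\Big)^{1/m}\ge\frac{cV}{N},$$
*where $c=c(r,\ell)>0$.*

*Proof.* Fix $m$ and the sample indices that form the blocks. Put $F=\prod_{j=1}^mD(B_{j-1},B_j)^{-b}$.

By Hadamard's inequality, any list of at most $3r$ labels in $[-n,n]^{r\ell}$ has $D\le\Lambda:=(3rn^2)^{r\ell/2}$. Let $A_0$ be the list of $r$ labels that is the standard basis in every component, so that $D(A_0)=1$. Almost surely,
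$$F\le\Lambda^{3r}\,D(A_0,B_0)^{-2r}\Big(\prod_{j=1}^mD(B_{j-1},B_j)^{-2r}\Big)D(B_m)^{-r}.$$
Take expectations, extend the domain of integration to all blocks, and apply Lemma 4 to $B_m,B_{m-1},\dots,B_0$ in turn. This gives
$$\mathbb E F\le\Lambda^{3r}(JV^{-b})^{m+1}.$$

Let $Z_m$ be the sum of $F$ over the at most $N^{b(m+1)}$ choices of indices. By Markov's inequality and a union bound, with probability at least $1-1/n$,
$$Z_m\le n2^m\Lambda^{3r}\big(J(N/V)^b\big)^{m+1}\qquad\text{for all }m\ge1.$$
Since $N/V\le n$, the right side is at most $n^{O(1)}(2J)^m(N/V)^{bm}$. For $m\ge\log n$, this is at most $C^m(N/V)^{bm}$ with $C=C(r,\ell)$. Each individual $F$ obeys the same bound. Raising it to the power $-1/(bm)$ proves the lemma. ∎

To apply the lemma to points, we use the region
$$R_d=\{s\,(p,1):p\in[0,1]^d,\ 1\le s\le2\}\subseteq[0,2]^{d+1}.$$
The parametrization by $(p,s)$ has Jacobian $s^d$. So $R_d$ has volume at least 1, and a uniform vector of $R_d$ determines a uniform point $p\in[0,1]^d$.

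We also need an elementary volume bound.

**Lemma 6.** *Let $W$ be a list of $2b$ labels with $D(W)>0$. For each $v\in W$ and $i\le\ell$, prescribe an interval of length at most 4 for $\langle y^i,v^i\rangle$. The set of $y\in(\mathbb R^r)^\ell$ meeting all these constraints has volume at most $16^{r\ell}/D(W)$.*

*Proof.* The matrix $W^i$ has at most $2^{4r}$ maximal minors, so one has absolute value at least $4^{-r}D(W^i)$. The corresponding $r$ constraints confine $y^i$ to a parallelepiped of volume at most $16^r/D(W^i)$. Multiply over $i$. ∎

## 3. A weighted pointer machine argument

Counting small subtrees of the memory graph is the basis of Afshani's framework [1]. We use overlapping subtrees and give them weights.

**Lemma 7.** *Suppose each input element carries a label. Let $\mathcal Y$ be a family of queries with a finite measure $\mu$, for which the answer is a measurable function of the query. Suppose a structure of size $S$ and parameters $m,K,\delta$ satisfy the following.*

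1. *Every query in $\mathcal Y$ has at least $b(m+1)$ answers and visits at most $Km$ nodes.*
2. *For every set $W$ of $2b$ input elements, $D(W)\cdot\mu\{q:q\text{ reports all of }W\}\le K$.*
3. *Any $m+1$ disjoint $b$-element subsets $B_0,\dots,B_m$ of one answer satisfy $\prod_{j=1}^mD(B_{j-1},B_j)\ge\delta^m$.*

*Then*
$$S\ge K^{-1}16^{-(4K+1)}\,m\,\delta\,\mu(\mathcal Y).$$

*Proof.* A *marked tree* is a tree of pointers in the structure, directed away from its top node, with $2b$ marked nodes that store distinct elements. For a marked tree $\tau$, let $|\tau|$ be its number of nodes and $W(\tau)$ the set of marked elements. Give it weight
$$w(\tau)=D(W(\tau))\,16^{-|\tau|}.$$
There are at most $S\,8^s$ marked trees with $s$ nodes. Indeed, such a tree is determined by its top node and three bits per node in preorder, recording which pointers are used and whether the node is marked.

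For each query $q$, fix an explored tree with at most $Km$ nodes. Select $b(m+1)$ of its nodes that store distinct answers. Make these choices depend only on the answer set, so that they are measurable.

Traverse the tree depth first, using fewer than $2Km$ steps. List the selected nodes in order of first visit, and cut the list into consecutive groups $B_0,\dots,B_m$ of size $b$.

For $1\le j\le m$, take the part of the walk from the first visit to the first node of $B_{j-1}$ until the first visit to the last node of $B_j$. It traces a connected subtree. Marking $B_{j-1}\cup B_j$ in this subtree gives a marked tree $\tau_j(q)$. These $m$ marked trees are distinct. Each step of the walk belongs to at most two parts, so
$$\sum_{j=1}^m|\tau_j(q)|\le(4K+1)m.$$
By the AM–GM inequality and condition 3,
$$\sum_{j=1}^mw(\tau_j(q))\ge m\,\delta\,16^{-(4K+1)}.\tag{1}$$

A marked tree $\tau$ can occur only for queries that report all of $W(\tau)$. Condition 2 therefore gives
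$$\int_{\mathcal Y}\sum_{j=1}^mw(\tau_j(q))\,d\mu(q)\le K\sum_\tau16^{-|\tau|}\le KS\sum_{s\ge1}2^{-s}=KS.\tag{2}$$
Integrating (1) and comparing with (2) proves the lemma. ∎

## 4. Proof of Theorem 2

Random points with thin slabs were used in [6, 9]. Tilings by parallel slabs, with varying widths of fixed product in the multilevel case, were used in [1, 3]. We apply Lemmas 5 and 7 to instances of these kinds.

In both parts, put $m=\lceil Q\rceil$ and $t=b(m+1)$. We will choose a parameter $H=\Theta(n/Q)$. If $H<64^\ell$, the claimed bound is a constant and there is nothing to prove. So assume $H\ge64^\ell$, and define
$$\mathcal H=\{h\in[8,\infty)^\ell:\ H\le h_1\cdots h_\ell\le2H\}.$$
For $\ell=1$ this is just $[H,2H]$. In general, if $h_1,\dots,h_{\ell-1}\in[8,H^{1/\ell}]$, then $h_\ell$ ranges over an interval of length $H/(h_1\cdots h_{\ell-1})$. Hence
$$\operatorname{vol}\mathcal H\ge H\big(\ln(H^{1/\ell}/8)\big)^{\ell-1}\ge H\Big(\frac{\ln H}{2\ell}\Big)^{\ell-1}.\tag{3}$$

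### (a) Reporting

Take $r=d+1$ and $H=2^{\ell-2}n/t$. Draw $n$ independent uniform labels from $R_d^\ell$. A label with components $v^i=s_i(p^i,1)$ belongs to the input point $(p^1,\dots,p^\ell)$. These points are independent and uniform.

**The queries.** A vector $y=(a,h,\beta)\in\mathbb R^{d-1}\times\mathbb R\times\mathbb R$ defines the slab
$$\sigma(y)=\{p\in\mathbb R^d:|\langle y,(p,1)\rangle|\le1\}.$$
Let $\mathcal Y_0$ consist of the queries $\sigma(y^1)\times\dots\times\sigma(y^\ell)$, where $y^i=(a^i,h_i,\beta_i)$ and
$$(h_1,\dots,h_\ell)\in\mathcal H,\qquad\|a^i\|_\infty\le\frac{h_i}{8d},\qquad\Big|\beta_i+\frac{h_i}2\Big|\le\frac{h_i}8.$$
Let $\mu$ be Lebesgue measure on $(y^1,\dots,y^\ell)$. For fixed $h_i$, the allowed pairs $(a^i,\beta_i)$ have volume $\Theta(h_i^d)$. By (3),
$$\mu(\mathcal Y_0)=\Omega(H^{d+1}\log^{\ell-1}H).$$

**Output sizes.** Above each point of $[0,1]^{d-1}$, the slab $\sigma(y^i)$ is an interval of length $2/h_i\le1/4$ with centre in $[1/4,3/4]$. So the slab meets the unit cube in volume exactly $2/h_i$. The output size of a fixed query is therefore binomial, with mean in $[2t,4t]$. By Chernoff's bounds, it lies outside $[t,8t]$ with probability at most $2e^{-t/4}\le2^{-m}$.

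Let $\mathcal Y\subseteq\mathcal Y_0$ be the set of queries with output size in $[t,8t]$. By Fubini's theorem and Markov's inequality, $\mu(\mathcal Y)\ge\mu(\mathcal Y_0)/2$ except with probability $2^{1-m}$. These probabilities sum to at most $4/n$ over all $m\ge\log n$. So with probability at least $1-5/n$, this inequality holds for every relevant $m$ and the conclusion of Lemma 5 holds as well.

**Conclusion.** Apply Lemma 7 to $\mathcal Y$ with a sufficiently large constant $K$.

- Condition 1 holds because $t\le k\le8t$ and $\lambda(Q+8t)=O(m)$.
- Condition 2 follows from Lemma 6, because a reported point has $|\langle y^i,v^i\rangle|\le2$ for all $i$.
- Condition 3 holds with $\delta=c/n$, by Lemma 5.

We obtain
$$S=\Omega\Big(\frac mn\,H^{d+1}\log^{\ell-1}H\Big)=\Omega(H^d\log^{\ell-1}H).$$

### (b) Stabbing

Take $r=d$ and $H=n/(2(2d)^\ell t)$. Let $R$ be the set of labels with components $v^i=(a^i,h_i)$, where $(h_1,\dots,h_\ell)\in\mathcal H$ and $a^i\in[0,h_i]^{d-1}$. Then $R\subseteq[0,n]^{d\ell}$. By (3), its volume satisfies $V\ge1$ and $V=\Omega(H^d\log^{\ell-1}H)$.

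Choose $t$ labels from $R$ that satisfy the conclusion of Lemma 5. For each chosen label $v$, create the $\ell$-slabs
$$\{x:\ j_i\le\langle x^i,v^i\rangle\le j_i+1\text{ for all }i\},\qquad j_i\in\{0,\dots,\lceil dh_i\rceil-1\},$$
and give each of them the label $v$. There are at most $t(2d)^\ell\cdot2H=n$ objects in total. Pad the input to size $n$ with objects that miss the cube $([0,1]^d)^\ell$.

Almost every point of this cube lies in exactly one object for each chosen label. Let $\mathcal Y$ be the set of these points, with Lebesgue measure. Condition 1 of Lemma 7 holds because $k=t$. Condition 2 follows from Lemma 6. Condition 3 holds with $\delta=cV/t$. Hence
$$S=\Omega(mV/t)=\Omega(H^d\log^{\ell-1}H).$$

### From slabs to simplices

The intersection of a slab with the unit cube is a union of $O(1)$ simplices. So the part of an $\ell$-slab inside $([0,1]^d)^\ell$ is a union of $O(1)$ products of simplices.

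In (a), ask these $O(1)$ queries and take the union of the visited nodes. In (b), replace each input object by its $O(1)$ pieces, and regard a stored piece as a copy of the original object. In both cases $n$ and $\lambda$ change only by constant factors. ∎

## 5. Proof of Theorem 3

We use the standard combinatorial consequence of the model [6]. A scheme of size $S$ over a faithful semigroup yields at most $S$ subsets of the input, called *generators*. If its query time is $Q$, every answer is a union of at most $Q$ generators. As above, it suffices to consider slab queries.

We follow Chazelle's strategy of bounding the contribution of large generators. The new ingredient is a periodic point set whose period depends on $S/n$. Put $e=d-1$.

The first lemma is due to Chazelle [6]. It also follows quickly from Lemma 5.

**Lemma 8.** *For every integer $L\ge1$, there is a set $U_0$ of $L^e$ points in $[0,L)^e$ such that every convex set $C$ contains $O(\operatorname{vol}C+\log2L)$ of them.*

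*Proof.* Assume $N=L^e\ge2$. Apply Lemma 5 to $R_e$, with $r=e+1$, $\ell=1$ and $n=N$, to obtain $N$ points in the unit cube.

Suppose a convex set $C$ contains $k\ge b(\lceil\log N\rceil+1)$ of them. Sort them by first coordinate and form $m+1=\lfloor k/b\rfloor$ consecutive blocks. Let $C_j\subseteq C$ be the convex hull of the points in blocks $j-1$ and $j$. No point of space lies in more than two of the $C_j$, and Cauchy–Binet gives $D(B_{j-1},B_j)=O(\operatorname{vol}C_j)$. By AM–GM and Lemma 5,
$$2\operatorname{vol}C\ge\sum_j\operatorname{vol}C_j=\Omega(m/N)=\Omega(k/N).$$
Now scale by $L$. ∎

**The instance.** Let $\alpha=(C_0S/n)^{1/e}$, where the constant $C_0\ge1$ is chosen below. If $2d\alpha>n$, then $n/S^{1/d}=O(1)$ and the theorem is trivial. Otherwise let $T\ge1$ be the largest power of two with $2d\alpha T^d\le n$. Then
$$t:=T^e=\Theta(n/S^{1/d}).$$
Let $L$ be the smaller of $T$ and the least power of two that is at least $\alpha^e$. Thus
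$$L=O\big(\min\{S/n,\ n/S^{1/d}\}\big).\tag{4}$$

Tile $[0,T)^e$ by cubes of side $L$ and place a translate of $U_0$ in each. This gives a set $U$ of $t$ points. The input is
$$P=U\times\{0,1,\dots,\lfloor d\alpha T\rfloor\}.$$
It has at most $n$ points, and we pad it with points outside all the queries. The queries are the slabs
$$\{(u,z):0\le a\cdot u+\beta-z\le1\},\qquad(a,\beta)\in[0,\alpha]^e\times[0,\alpha T].$$
They have total Lebesgue measure $\alpha^dT$. Almost every query contains exactly one input point above each $u\in U$. For a generator $G$, let $\mu(G)$ be the measure of the queries containing it.

**Lemma 9.** *There are constants $C_1,C_2\ge1$, depending only on $d$, such that $|G|>C_1\log2L$ implies $|G|\,\mu(G)\le C_2$.*

*Proof.* Assume $\mu(G)>0$. Then $G$ projects injectively onto a set $G'\subseteq U$.

Choose $u_0\in G'$. For $i=1,\dots,e$, choose $u_i\in G'$ farthest from the affine hull of $u_0,\dots,u_{i-1}$, and let $w_i$ be that distance. Then $w_1\ge\dots\ge w_e\ge0$. Choose an orthonormal basis $f_1,\dots,f_e$ such that
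$$u_i-u_0\in w_if_i+\operatorname{span}(f_1,\dots,f_{i-1}).$$
The set $G'$ lies in the box $C=\{u:|(u-u_0)\cdot f_i|\le w_i\text{ for all }i\}$. Put
$$\Phi=\prod_{i=1}^e(w_i+1/\alpha).$$

For a query containing $G$, each $a\cdot(u_i-u_0)$ lies in a fixed interval of length 2. So, given $a\cdot f_1,\dots,a\cdot f_{i-1}$, the coordinate $a\cdot f_i$ lies in an interval of length at most
$$\min\{2/w_i,\ 2\sqrt e\,\alpha\}=O\big(1/(w_i+1/\alpha)\big).$$
Given $a$, the offset $\beta$ lies in an interval of length 1. Hence $\mu(G)=O(1/\Phi)$.

Let $\nu$ be the number of tiles meeting $C$. Applying Lemma 8 in each tile gives $|G|=O(\Phi+\nu\log2L)$. These tiles lie within distance $\sqrt e\,L$ of $C$, so $\nu=O(\prod_i(1+w_i/L))$.

If $L=T$ or $w_1\le L$, then $\nu=O(1)$. Otherwise $L\ge\alpha^e$ and $w_1>L$. In that case $1+w_1/L\le2w_1/L$, and $1+w_i/L\le\alpha(w_i+1/\alpha)$ for $i\ge2$. Therefore
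$$\nu=O(\Phi\,\alpha^{e-1}/L)=O(\Phi L^{-1/e}),$$
so $\nu\log2L=O(\Phi)$.

In every case, $|G|=O(\Phi+\log2L)$. For large enough $C_1$, the hypothesis thus gives $|G|=O(\Phi)$, and the lemma follows. ∎

Call $G$ *large* if $|G|>C_1\log2L$. By Lemma 9, the expected total size of the large generators contained in a random query is at most $C_2S/(\alpha^dT)$. By the maximality of $T$,
$$t\,\alpha^dT=\alpha^e\cdot\alpha T^d\ge\frac{C_0S}{d\,2^{d+1}}.$$
Choose $C_0=d\,2^{d+2}C_2$. The expectation is then at most $t/2$.

So some query contains $t$ points, at least half of which must be covered by generators of size at most $C_1\log2L$. Hence $Q\ge t/(2C_1\log2L)$. Together with (4), this proves Theorem 3. ∎

## 6. The upper bound in Theorem 1

We now give a structure with no extra logarithmic factors anywhere in the range of $Q$. The construction combines known tools. The order of its levels, and the thinning of levels in Step 5, are due to Chan and Zheng [5].

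A *prism* is the intersection of at most $d$ vertical halfspaces with two further halfspaces. A *half-prism* has only one further halfspace. A simplex decomposes into $O(1)$ prisms [5, §2.2], so it suffices to answer prism queries. Degeneracies, including vertical hyperplanes under duality, are handled by the usual symbolic perturbation.

We use the following results for a set $P$ of $N$ points. The data structures among them run on a pointer machine.

**(T1) Linear space [4, 13].** An intersection of $O(1)$ halfspaces can be reported with space $O(N)$ and time $O(N^{1-1/d}+k)$.

**(T2) Partitions [11, 12].** For $2\le g\le N$, a set of $N$ points in $\mathbb R^j$ can be split into $O(g)$ classes of size $O(N/g)$, each enclosed in a simplex, so that every hyperplane crosses $O(g^{1-1/j})$ simplices. For $j\ge2$ there is also a *shallow* partition of the same size. In it, the boundary of any halfspace containing at most $N/g$ points crosses $O(g^{1-1/\lfloor j/2\rfloor}+\log g)$ simplices.

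**(T3) Hierarchical cuttings [7], in dual form.** There are a constant $\rho>1$ and a bounded-degree tree with $O(\rho^{di})$ nodes at each depth $i\le\lceil\log_\rho N\rceil$. A node $v$ at depth $i$ has a set $P_v$ of at most $N/\rho^i$ points, and the root has $P$. If $u$ is the parent of $v$, then $P_u=P_v\sqcup P_v^+\sqcup P_v^-$. A halfspace $h$ determines a sign $\pm$ and a path $v_0,v_1,\dots$ from the root, found in constant time per step, such that for every $i$,
$$P\cap h=(P_{v_i}\cap h)\sqcup P_{v_1}^\pm\sqcup\dots\sqcup P_{v_i}^\pm.$$
These sets are stored only where we say so.

**(T4) Fast half-prism queries [5, §2.4].** For any fixed $\varepsilon>0$, half-prisms can be reported with space $O(N^{d-1+\varepsilon})$ and time $O(\log N+k)$.

**Step 1. Halfspaces in linear space and time $O(N^{\gamma_0}+k)$, for some $\gamma_0<1-1/d$.**

Take a shallow partition with $g=N^{1/(2d)}$. Build (T1) on each class and on all of $P$. A query first counts the crossed simplices, in time $O(g)$.

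If the count exceeds the bound in (T2), then $k>N/g\ge N^{1-1/d}$, and the global structure takes time $O(k)$. Otherwise, list the classes inside the halfspace and query the crossed ones. This takes time
$$O\big(g+g^{1-2/d}(\log g)(N/g)^{1-1/d}+k\big),$$
which has the required form.

**Step 2. Half-prisms in linear space and time $O(N^\gamma+k)$, for some $\gamma<1-1/d$.**

Partition the projections of the points to $\mathbb R^{d-1}$, with $g=N^\eta$. Build (T1) and the Step 1 structure on each class. Use (T1) on the classes crossed by a vertical boundary, and Step 1 on the classes inside all the vertical halfspaces. The time is
$$O\big(gN^{\gamma_0}+g^{1-1/(d-1)}(N/g)^{1-1/d}+k\big).$$
This has the required form for a small constant $\eta>0$.

**Step 3. A trade-off for half-prisms.** For any $s\ge1$, we obtain space $O(N+N^ds^{1-d}\log^{d+1}N)$ and time $O(s^\gamma\log^{d+1}N+k)$.

Define structures $\mathcal D_j$ for point sets known to satisfy all but $j$ of the query's at most $d+1$ constraints. The structure $\mathcal D_0$ is a list. For $j\ge1$ and $N\le s$, use Step 2. Otherwise build (T3) down to the first depth $i$ with $N/\rho^i\le s$. Store the leaf sets by Step 2, and store each $P_v^\pm$ in a copy of $\mathcal D_{j-1}$. A query follows the path of one unresolved constraint.

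By induction, $\mathcal D_j$ has size $O(N+N^ds^{1-d}\log^jN)$. Indeed, for $N>s$ the leaves use $O((N/s)^ds)$ space, and each of the $O(\log N)$ levels uses $O(N^ds^{1-d}\log^{j-1}N)$ space. A query makes $O(\log N)$ calls to $\mathcal D_{j-1}$ and one call to a leaf, all on disjoint sets. Its time is therefore $O(s^\gamma\log^jN+k)$. Take $j=d+1$.

**Step 4. Prisms, for $n^{1/(2d)}\le Q\le n^{1-1/d}$.**

Put $M=Q^{d/(d-1)}$ and $s=M^{1+\eta}$, where the constant $\eta>0$ satisfies $(1+\eta)\gamma<1-1/d$. Build (T3) down to the first depth $i$ with $n/\rho^i\le M$. Store the leaf sets by (T1), and store each $P_v^\pm$ by Step 3 with parameter $s$. A query follows the path of one nonvertical constraint, which leaves a half-prism query on each $P_v^\pm$ along the path.

Since $M\ge n^{1/(2d)}$, any fixed positive power of $M$ absorbs polylogarithmic factors. The total space is
$$O\big(n^dM^{1-d}+n^ds^{1-d}\log^{d+2}n\big)=O\big((n/Q)^d\big).$$
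The query time is $O(M^{1-1/d}+s^\gamma\log^{d+2}n+k)=O(Q+k)$.

**Step 5. Prisms, for $\log n\le Q<n^{1/(2d)}$.**

Put $M=Q^{2d}$. Build (T3) down to the first depth $i^*$ with $n/\rho^{i^*}\le M$. Pad each leaf set to $\Theta(M)$ points and store it by Step 4. The leaves take space $O((n/M)^d(M/Q)^d)=O((n/Q)^d)$, and a leaf query takes time $O(Q+k)$.

Let $\varepsilon=1/(2d+2)$. Select depths by
$$i_0=0,\qquad N_j=n/\rho^{i_j},\qquad i_{j+1}=\min\{i^*,\ i_j+\lceil\varepsilon\log_\rho N_j\rceil\},$$
stopping at $i^*$. For each node $v$ at depth $i_{j+1}$ and each sign, take the union of the sets $P_u^\pm$ over the nodes $u$ on the path to $v$ at depths $i_j+1,\dots,i_{j+1}$. This union has at most $N_j$ points. Store it by (T4).

Since $N_{j+1}\ge N_j^{1-\varepsilon}/\rho$, stage $j$ uses space
$$O\big((n/N_{j+1})^dN_j^{d-1+\varepsilon}\big)=O\big(n^dN_j^{-1/2}\big).$$
The values $N_j$ of these stages decrease at least geometrically and exceed $M$. The total is therefore $O(n^dM^{-1/2})=O((n/Q)^d)$.

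Except at the last stage, $N_{j+1}\le N_j^{1-\varepsilon}$, so $\sum_j\log N_j=O(\log n)$. The query time is $O(\log n+Q+k)=O(Q+k)$.

Finally, (T1) handles $Q\ge n^{1-1/d}$. This proves the upper bound $O(n+(n/Q)^d)$ throughout the range and completes the proof of Theorem 1. ∎
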